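\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}

\title{Sharp dimension bounds for ideal hyperbolic Coxeter polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Felikson and Tumarkin proved that a simple ideal hyperbolic Coxeter polytope has
dimension at most $8$. We prove that every ideal hyperbolic Coxeter polytope,
simple or not, has dimension at most $6$, and that a simple one has dimension at
most $5$. Both bounds are attained. The proof studies a pair of vertices that are
closest as seen from an interior point. It uses no computer calculations.
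\end{abstract}

\section{Introduction}

A \emph{Coxeter polytope} in $\HH^n$ is a convex polytope of finite volume whose
dihedral angles are submultiples of $\pi$. It is \emph{ideal} if all its vertices
lie on $\partial\HH^n$, and \emph{simple} if each vertex lies on exactly $n$
facets.

\paragraph{Previous results.}
Felikson and Tumarkin \cite{FT} proved that simple ideal Coxeter polytopes satisfy
$n\le8$. This is still the bound quoted in \cite{GZ}. Without simplicity, the only
bounds we know of are those valid for all Coxeter polytopes of finite volume:
$n\le995$ by Prokhorov and Khovanskii \cite{Pr,Kh}, improved in recent preprints
to $n\le81$ by Guo and Zheng \cite{GZ} and to $n\le57$ by Kolpakov \cite{KLP}.
For ideal \emph{right-angled} polytopes, Kolpakov proved $n\le6$ in \cite{K12} and
the sharp bound $n\le4$ in \cite{KRA}.

\paragraph{New results.}
We remove the hypothesis of simplicity, and we find the optimal bound both with
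and without it.

\begin{theorem}\label{A}
Let $n\ge2$. An ideal Coxeter polytope exists in $\HH^n$ if and only if $n\le6$.
In particular, every Coxeter polytope of dimension at least $7$ has a finite
vertex.
\end{theorem}

\begin{theorem}\label{B}
The largest $n$ for which $\HH^n$ contains a simple ideal Coxeter polytope is $5$.
\end{theorem}

What is new is the two upper bounds. The polytopes that attain them are classical
(Section~\ref{s:ex}).

\paragraph{Method.}
Fix an interior point and take two vertices that are closest in the visual metric.
They span an edge, and the interior point determines a vector $z$ with $|z|<1$ in
the Weyl chamber transverse to this edge. Minimality gives lower bounds for the
projections of $z$ to the irreducible factors of the chamber. For $n\ge7$ these
force $|z|\ge1$, unless the edge has type $E_6$, $E_7$ or $E_8$. We show that type
$E_6$ does not occur, and we avoid the other two types by grouping the vertices
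into clusters before choosing the pair.

The study of the diagrams at the two ends of an edge comes from \cite{FT}.
Kolpakov \cite[\S2.2]{KLP} also splits a vector of norm less than $1$ over the
components of a diagram, at a farthest vertex of a compact polytope. That a
closest pair spans an edge is a familiar fact about Delaunay triangulations
\cite{SH}.

\section{The two ends of an edge}\label{s:edge}

Until Section~\ref{s:ex}, $P\subset\HH^n$ is an ideal Coxeter polytope, $n\ge6$,
and $d=n-1$. We identify facets with nodes of the Coxeter diagram. For a face $F$,
let $\Sigma_F$ be the diagram formed by the facets containing $F$. We use the
following standard facts \cite{Vi}.
\begin{itemize}
\item For distinct facets $a,b$, let $-g(a,b)$ be the Lorentz product of their
outward unit normals. Then $g(a,b)\ge1$, or $g(a,b)=\cos(\pi/k)$ for an integer
$k\ge2$.
\item For a vertex $v$, the diagram $\Sigma_v$ is a disjoint union of connected
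affine diagrams of total rank $d$. The \emph{link} of $v$, that is, its
horospherical section, is the orthogonal product of the corresponding Euclidean
simplices. The diagrams of the edges at $v$ are obtained by deleting one node from
each component of $\Sigma_v$.
\end{itemize}

\subsection{Coordinates}

Let $e=vv'$ be an edge. Use the upper half-space $\R^d\times\R_{>0}$ with
$v=\infty$ and $v'=0$. The vertical projection $Q\subset\R^d$ of $P$ is the link
of $v$. Since $P$ is ideal, \emph{the vertices of $Q$ are vertices of $P$}, namely
the neighbours of $v$.

The facets containing $e$ cut out a Weyl chamber of type $\Sigma_e$ in $\R^d$. For
$i\in\Sigma_e$, let $\omega_i$ be the unit vector along the edge of the chamber
not lying in the wall $i$, and put $\gamma_{ij}=\ip{\omega_i}{\omega_j}\ge0$. The
neighbours of $0$ in $Q$ are points $x_i=\ell_i\omega_i$ with $\ell_i>0$.

Inversion in the unit sphere preserves the chamber and exchanges $0$ and $\infty$.
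In the \emph{inverted picture} we see the link $Q'$ of $v'$, in which the
neighbours of $0$ are points $\ell'_i\omega_i$. In the original picture these
vertices of $P$ are $x_i^*=\omega_i/\ell_i'$. The $2$-face $F_i$ with diagram
$\Sigma_e\setminus\{i\}$ is an ideal polygon with consecutive vertices
$x_i,v,v',x_i^*$. Hence
\begin{equation}\label{lambda}
\lambda_i:=\ell_i\ell_i'\ge1,\qquad\text{with equality exactly when $F_i$ is a
triangle.}
\end{equation}
The number $\lambda_i$ is a cross-ratio, so it depends only on $e$ and $F_i$.

Let $C$ be a component of $\Sigma_e$. It lies in one component of $\Sigma_v$, and
we let $a$ be the node deleted from that component. Define $b$ in the same way at
$v'$. For $i\in C$, the facets $a$ and $b$ cut out the sides $vx_i$ and $v'x_i^*$
of $F_i$. Their traces on $\R^d$ are a hyperplane $\ip\alpha x=1$ and a sphere
$|x|^2=\ip\beta x$ with centre $\beta/2$. Thus
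\begin{equation}\label{gram}
\ip\alpha{\omega_i}=\frac1{\ell_i},\quad
\ip\beta{\omega_i}=\frac1{\ell_i'}\quad(i\in C),\qquad
g(a,b)=\frac{2-\ip\alpha\beta}{|\alpha||\beta|}.
\end{equation}
So $x_i^*$ is the second point where the line $\R\omega_i$ meets the sphere, while
$\ip\beta{\omega_j}=0$ for all $j$ outside the affine component of $b$. Any vertex
of $Q$ can play the role of $v'$, so we obtain:
\begin{itemize}
\item[(S)] If a hemispherical facet contains a vertex $x$ of $Q$, and the line of
an edge of $Q$ at $x$ meets its boundary sphere in a second point, then this point
is a vertex of $P$.
\end{itemize}

We call $C$ \emph{cyclic at $v$} if its affine component is $\wt A_k$ with
$k\ge2$. Otherwise the affine component is a tree, and $a$ is joined to exactly
one node $m$ of $C$, the \emph{anchor of $C$ at $v$}. The projection of $\alpha$
to the span of $C$ is then $\omega_m/\ell_m$, so
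\begin{equation}\label{anchor}
\ell_i=\ell_m/\gamma_{mi}\qquad(i\in C).
\end{equation}

\subsection{Data on root systems}\label{s:data}

The following can be read from the tables in \cite{Bo}.

For $A_k$, the vector $\omega_i$ is proportional to the fundamental weight
$\varpi_i$, and $\ip{\varpi_i}{\varpi_j}=i(k+1-j)/(k+1)$ for $i\le j$. The vector
$\theta=\varpi_1+\varpi_k$ has $|\theta|^2=2$ and $\ip\theta{\varpi_i}=1$. In the
cyclic case, $\alpha$ is a positive multiple of $\theta$.

Let $u_j=(1,\dots,1,0,\dots,0)\in\R^k$ have $j$ ones. For $B_k$, the vector
$\omega_j$ is proportional to $u_j$. The same holds for $D_k$, whose nodes we call
$1,\dots,k-2,+,-$, with $u_+=u_k$ and $u_-=(1,\dots,1,-1)$. By inspection of the
affine diagrams, an anchor of $B_k$ or $D_k$ is an end node or the node $2$.

Suppose that an affine diagram is a tree, and label each vertex of its simplex by
the opposite facet. The edges of the simplex that correspond to edges of the tree
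are mutually orthogonal (see also \cite{Fi}). So \emph{squared distances between
vertices add along paths of the tree}. Up to a common factor, the squared lengths
of these edges are:
\begin{itemize}
\item $1$ for every edge of $\wt C_k$;
\item $2$ for the edges of the forks of $\wt B_k$ and $\wt D_k$, and $1$ for the
other edges;
\item $1,\frac13$ for $\wt G_2$ and $1,\frac13,\frac16,\frac12$ for $\wt F_4$,
starting from the affine node;
\item $2/(\mu\mu')$ for an edge of $\wt E_k$ whose ends have marks $\mu,\mu'$.
\end{itemize}
The diagram $\wt E_6$ has a central mark $3$ and three legs with marks $2,1$. The
diagram $\wt E_7$ is a chain $1,2,3,4,3,2,1$ with a node of mark $2$ attached to
the $4$. The diagram $\wt E_8$ is a chain $1,2,3,4,5,6,4,2$ with a node of mark
$3$ attached to the $6$. The marks of the neighbours of a node of mark $\mu$ add
up to $2\mu$. By \eqref{anchor}, these data also give the numbers $\gamma_{mi}$.

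\subsection{Edges of type $E_d$}

Let $d\in\{6,7,8\}$ and $\Sigma_e=E_d$. Both ends of $e$ then have diagram
$\wt E_d$, with the same anchor $m$. By \eqref{lambda}--\eqref{anchor},
\begin{equation}\label{Ed}
\lambda_i=\lambda_m/\gamma_{mi}^2,\qquad g(a,b)=2\lambda_m-1\ge1.
\end{equation}

\begin{lemma}\label{E6}
If $d=6$, then no edge has diagram $E_6$.
\end{lemma}

\begin{proof}
Otherwise some vertex has diagram $\wt E_6$. Its unique subdiagram $D_4$ defines a
$3$-face $G$. The three edges of $G$ at this vertex have diagram $E_6$, so their
other ends have diagram $\wt E_6$. By connectedness, all vertices and edges of $G$
are of these types. By \eqref{Ed} and \S\ref{s:data}, every side of every $2$-face
of $G$ has $\lambda\ge8/3$.

Some $2$-face of $G$ has at most five sides. Place its vertices at $\infty$ and at
$0=t_0<\dots<t_r=1$, where $r\le3$. The two vertical sides have $\lambda=1/t_1$
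and $\lambda=1/(1-t_{r-1})$. Hence $t_1\le3/8$ and $t_{r-1}\ge5/8$, so $r=3$. But
then the side $t_0t_1$ has $\lambda=t_2/(t_2-t_1)\le5/2$, a contradiction.
\end{proof}

For $d\in\{7,8\}$, call a vertex \emph{exceptional} if its diagram is $\wt E_d$,
and an edge \emph{exceptional} if its diagram is $E_d$. For other $d$, nothing is
exceptional. A \emph{cluster} is the vertex set of a connected component of the
graph formed by all vertices of $P$ and the exceptional edges.

A non-exceptional vertex is a cluster by itself. If $d=8$, an exceptional vertex
lies on exactly one exceptional edge. If $d=7$, it lies on exactly two. These are
sides of the $2$-face defined by the unique subdiagram $E_6\subset\wt E_7$, and by
walking around this face we see that all its sides are exceptional. So every
cluster is the vertex set of a face of dimension at most $2$ whose edges are all
exceptional.

\begin{lemma}\label{cluster}
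Let $F$ be a $2$-face whose vertices are not all in one cluster.
\begin{enumerate}
\item[(a)] Two distinct vertices of $F$ in the same cluster are the ends of an
exceptional side of $F$.
\item[(b)] Suppose that $F$ has an exceptional side, and let the facets $a,b$ cut
out the two adjacent sides. Then $g(a,b)\ge1$, and $a,b$ are joined to the same
nodes of $\Sigma_F$.
\item[(c)] If in addition $F$ is a triangle, then $\Sigma_F=D_6$ for $d=7$ and
$\Sigma_F=E_7$ for $d=8$, and neither $a$ nor $b$ is joined to $\Sigma_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
The face spanned by the cluster meets $F$ in a proper face of $F$, which gives
(a). For (b), apply \eqref{Ed} to the exceptional side: in its diagram, both $a$
and $b$ are joined only to $m$. Finally $\lambda_i>1$ for $i\ne m$, so a triangle
must have diagram $E_d\setminus\{m\}$. This gives (c).
\end{proof}

\section{The closest pair}\label{s:pair}

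Fix an interior point $o$ of $P$. In the Klein model centred at $o$, the vertices
of $P$ are unit vectors. Let $\delta$ be the Euclidean distance between them.
\emph{Choose vertices $v,v'$ in different clusters with $\delta(v,v')$ minimal.}

They span an edge. Indeed, any other vertex $w$ lies in a different cluster from
one of them, say from $v$. Then $\ip wv\le\ip{v'}v$ and $\ip w{v'}<1$. So among
all vertices, the linear function $\ip{\,\cdot\,}{v+v'}$ is maximal exactly at $v$
and $v'$.

From now on $e=vv'$ is this edge. It is not exceptional. We use the coordinates of
Section~\ref{s:edge}, scaled so that $o=(z,h)$ with $|z|^2+h^2=1$. The inversion
fixes $o$, so the setting is symmetric in $v$ and $v'$. Put
$c_i=\ip z{\omega_i}$. Since $z\in Q$, we have $c_i\ge0$. Let $\eps(C)$ be the
squared norm of the projection of $z$ to the span of a component $C$ of
$\Sigma_e$. Then
\begin{equation}\label{budget}
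\sum_C\eps(C)=|z|^2<1.
\end{equation}
We will contradict \eqref{budget}, often by giving a vector $y\ne0$ with
$\ip zy\ge|y|$. We use the inequality of arithmetic and geometric means without
comment.

For $x,x'\in\R^d$, the visual metric is given by
\[
\delta(x,\infty)=\frac{2h}{|o-x|},\qquad
\delta(x,x')=\frac{2h\,|x-x'|}{|o-x|\,|o-x'|},\qquad
|o-x|^2=1+|x|^2-2\ip zx .
\]
In particular $\delta(v,v')=2h$. By minimality, vertices $x,x'\in\R^d$ of $P$
satisfy
\begin{align}
|o-x|&\le1&&\text{if $x$ and $v$ are in different clusters,}\label{P1}\\
|o-x|\,|o-x'|&\le|x-x'|&&\text{if $x$ and $x'$ are in different
clusters.}\label{P2}
\end{align}
Suppose that $x=s\omega$ and $x'=t\omega$, where $|\omega|=1$ and $0\le s<t$, and
put $c=\ip z\omega$. The identity
\[
(1+s^2-2sc)(1+t^2-2tc)-(t-s)^2=(1+st-2sc)(1+st-2tc)
\]
shows that \eqref{P2} implies
\begin{equation}\label{ray}
2\ip z\omega\ge s+1/t.
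\end{equation}

Let $i\in\Sigma_e$, let $a,b,\alpha,\beta$ belong to the component of $i$, and let
$u$ be any positive multiple of $\omega_i$. We will use three inequalities, each
written here in two equivalent forms:
\begin{align*}
2c_i&\ge\ell_i,& 2\ip zu&\ge|u|^2/\ip\alpha u;\tag{I}\\
2c_i&\ge1/\ell_i,& 2\ip zu&\ge\ip\alpha u;\tag{II}\\
2c_i&\ge1/\ell_i+1/\ell_i',& 2\ip zu&\ge\ip{\alpha+\beta}u.\tag{III}
\end{align*}
We write (I$'$) and (II$'$) for the versions with $v$ and $v'$ exchanged.

\begin{lemma}\label{valid}
Inequality {\rm(I)} holds unless the edge $vx_i$ is exceptional.

Inequality {\rm(II)} holds unless all of the following are true: $v'$ is
exceptional, $F_i$ is a triangle, and $\Sigma_e$ is $D_6+A_1$ or $E_7+A_1$ with
$i$ the node of $A_1$.

Inequality {\rm(III)} holds if $\lambda_i>1$ and at least one of the following is
true:
\begin{enumerate}
\item[(a)] $d\notin\{7,8\}$;
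\item[(b)] $g(a,b)<1$;
\item[(c)] some node of $\Sigma_e\setminus\{i\}$ is joined to exactly one of
$a,b$;
\item[(d)] the edge $vx_i$ is exceptional.
\end{enumerate}
\end{lemma}

\begin{proof}
Inequality (I) is \eqref{P1} for $x_i$, and (II) is \eqref{ray} for the pair
$0,x_i$. The exceptions come from Lemma~\ref{cluster}(a),(c) applied to $F_i$.

Inequality (III) is \eqref{ray} for the pair $x_i^*,x_i$. If these two vertices
are in one cluster, then $F_i$ is a quadrilateral with exceptional side
$x_ix_i^*$. This is incompatible with (a), and by Lemma~\ref{cluster}(b) also with
(b) and (c). Under (d), the opposite vertices $v,x_i^*$ would be in one cluster,
contrary to Lemma~\ref{cluster}(a).
\end{proof}

We note three consequences:
\[
\text{(I), (II)}\Rightarrow c_i\ge\tfrac12,\qquad
\text{(I), (I$'$)}\Rightarrow c_i^2\ge\lambda_i/4,\qquad
\text{(III)}\Rightarrow c_i^2\ge1/\lambda_i .
\]
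Also, pairing $z$ with $\omega_i+\omega_j$ gives
\begin{equation}\label{two}
\eps(C)\ge\frac{2c_ic_j}{1+\gamma_{ij}}\qquad(i,j\in C).
\end{equation}
Put $\varphi(\gamma)=1/(2\gamma(1+\gamma))$. This function is decreasing, and
$\varphi(1/\sqrt k)=k/(2\sqrt k+2)$.

\begin{lemma}\label{est}
Let $C$ have anchor $m$ at $v$.
\begin{enumerate}
\item[(a)] If {\rm(II)} holds for $m$ and {\rm(I)} holds for $i\in C$, then
$\eps(C)\ge\varphi(\gamma_{mi})$.
\item[(b)] Suppose that $C$ has anchor $m'\ne m$ at $v'$ and that $\lambda_m>1$.
If {\rm(I)} holds for $m'$ and {\rm(I$'$)} holds for $m$, then
$\eps(C)\ge1/(2\gamma_{mm'})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{anchor} we have $c_mc_i\ge1/(4\gamma_{mi})$. Apply \eqref{two}.

(b) Put $\gamma=\gamma_{mm'}$, $p=\ell_m$ and $q=\ell'_{m'}$. Then
$\lambda_m=\lambda_{m'}=pq/\gamma$. By Lemma~\ref{valid}(c), inequality (III)
holds for $m$ and $m'$, so
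\[
4c_mc_{m'}\ge(1/p+\gamma/q)(\gamma/p+1/q)\ge(1+\gamma)^2/(pq).
\]
By (I) and (I$'$) we also have $4c_mc_{m'}\ge pq/\gamma^2$. Hence
$4c_mc_{m'}\ge(1+\gamma)/\gamma$. Apply \eqref{two}.
\end{proof}

\section{Neither end is exceptional}\label{s:generic}

In this section neither $v$ nor $v'$ is exceptional. Then (I), (II), (I$'$) and
(II$'$) hold for all nodes. In particular all $c_i\ge1/2$, and all
$\eps(C)\ge1/4$.

\begin{lemma}\label{cycle}
Let $C=A_k$ with $k\ge3$ be cyclic at both ends. Then $\lambda_1=\lambda_k>1$ and
$\eps(C)\ge k(k+2)/(6(k+1))$.
\end{lemma}

\begin{proof}
Write $\alpha=A\theta$ and $\beta=B\theta$, where we may assume $A\le B$. By
\eqref{gram}, $g=g(a,b)$ equals $1/(AB)-1$, and
$\lambda_1=\lambda_k=k(1+g)/(k+1)$. Since $0<1/k<1/2$, we have $g\ne1/k$, so
$\lambda_1>1$.

If $g<1$, then (III) holds for $1$ and $k$. Since $\gamma_{1k}=1/k$, inequality
\eqref{two} gives $\eps(C)\ge2/(1+g)>1$, which is impossible. So $g\ge1$ and
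$A^2\le1/2$. Let $\rho=\sum\varpi_i$, so that $|\rho|^2=k(k+1)(k+2)/12$. By (I),
\[
\ip z\rho\ge\sum_i\frac{|\varpi_i|^2}{2A}=\frac{k(k+2)}{12A}.
\]
The claim follows from $\eps(C)\ge\ip z\rho^2/|\rho|^2$.
\end{proof}

\begin{lemma}\label{table}
A component $C$ of rank $k$ satisfies $\eps(C)\ge w_k$, where
\[
w_1=\tfrac14,\quad w_2=\tfrac13,\quad w_3=\tfrac12,\quad w_4=\tfrac23,\quad
w_k=\tfrac34\ \ (k\ge5).
\]
\end{lemma}

\begin{proof}
Note that $\varphi(1/\sqrt k)\ge w_k$ for all $k$.

\emph{Type $A_k$.} Suppose that $C$ has an anchor $m$ at some end. Since
$\gamma_{1m}\gamma_{mk}=1/k$, one of the two factors is at most $1/\sqrt k$, and
Lemma~\ref{est}(a) applies. Otherwise $C$ is cyclic at both ends. For $k=2$, use
\eqref{two} with $c_1,c_2\ge1/2$ and $\gamma_{12}=1/2$. For $k\ge3$, use
Lemma~\ref{cycle}.

\emph{Types $B_k$ and $D_k$.} If some anchor $m$ is an end node, then
$\gamma_{mi}=1/\sqrt k$ for some $i$, and Lemma~\ref{est}(a) applies. Otherwise
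both anchors are the node $2$, and by \eqref{lambda} we may assume $\ell_2\ge1$.
Write $k$ for the node $+$ in type $D_k$. Then (I) gives
$c_1c_k\ge1/(4\gamma_{12}\gamma_{2k})=\sqrt k/4$, so
$\eps(C)\ge\varphi(1/\sqrt k)$ by \eqref{two}.

\emph{Types $G_2$, $F_4$ and $E_8$.} The affine component at $v$ is $\wt G_2$,
$\wt F_4$ or $\wt E_8$. Let $xx'$, with $|x|<|x'|$, be the shortest edge of the
corresponding simplex factor of $Q$ through $0$. By \S\ref{s:data}, the ratio
$|x-x'|^2/|x|^2$ equals $1/3$, $1/8$ or $1/24$ respectively.

The vertices $x,x'$ are in different clusters. Otherwise $vxx'$ would be a
triangular face with exceptional side $xx'$. By Lemma~\ref{cluster}(c), two nodes
of the affine component would then be joined to none of its other nodes, which is
false.

So by \eqref{P2}, some $w\in\{x,x'\}$ satisfies
$|x-x'|\ge|o-w|^2\ge2|w|\bigl(1-\sqrt{\eps(C)}\bigr)$. Hence $\sqrt{\eps(C)}$ is
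at least $1-1/\sqrt{12}$, $1-1/\sqrt{32}$ or $1-1/\sqrt{96}$. The squares of these
numbers exceed $0.50$, $0.67$ and $0.80$ respectively.

\emph{Types $E_6$ and $E_7$.} Suppose that at some end the affine component is
$\wt E_8$. Then $\gamma_{mi}\le1/\sqrt3$ for some $i$, so $\eps(C)>1/2$ by
Lemma~\ref{est}(a). This $\wt E_8$ contains a second component of $\Sigma_e$.
Since the end is not exceptional, there is also a third component. This
contradicts \eqref{budget}.

So the affine component is $\wt E_k$ at both ends, and the two anchors agree. For
$E_7$, some node has $\lambda_i\ge3$, so $c_i^2\ge3/4$. For $E_6$, two nodes with
$\gamma_{ij}=1/2$ have $\lambda_i=\lambda_j\ge8/3$, so $\eps(C)\ge8/9$ by
\eqref{two}.
\end{proof}

We need more detail when $\Sigma_e$ itself is $B_d$ or $D_d$. Each end then has
diagram $\wt B_d$, $\wt C_d$ or $\wt D_d$, and the anchors $\kappa$ at $v$ and
$\kappa'$ at $v'$ lie in $\{1,2\}$. There is $s>0$ such that
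\[
x_1=\kappa s\,u_1,\qquad x_j=s\,u_j\quad\text{for all other nodes }j.
\]
Define $s'$ in the same way at $v'$. By symmetry we assume $s\ge s'$. Since
$\lambda_2=2ss'\ge1$, we get
\begin{equation}\label{BD}
s\ge\frac1{\sqrt2},\qquad \ip z{u_1}\ge\frac1{2s},\qquad
\ip z{u_d}\ge\frac{ds}2 .
\end{equation}
The second inequality is (II) if $\kappa=1$, and follows from (I) and
$s\ge1/(2s)$ if $\kappa=2$. The third is (I).

\begin{prop}\label{generic}
If $d\ge6$, then at least one of $v,v'$ is exceptional.
\end{prop}

\begin{proof}
Suppose not. If $\Sigma_e$ is disconnected, then Lemma~\ref{table} contradicts
\eqref{budget}. This is clear for four or more components. For three components,
either one has rank at least $3$ or all have rank $2$. For two components, the
ranks are at least $(5,1)$, $(4,2)$ or $(3,3)$. In each case the sum of the $w_k$
is at least $1$.

So $\Sigma_e$ is connected. It is not $E_6$, by Lemma~\ref{E6}, and it is not
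$E_7$ or $E_8$, since $e$ is not exceptional. If it is $A_d$, then it is cyclic at
both ends, and Lemma~\ref{cycle} gives $|z|^2\ge8/7$. The types $B_d$ and $D_d$
remain.

For $d\ge7$, take $y=u_1+u_d$. By \eqref{BD},
\[
\ip zy\ge\frac1{2s}+\frac{ds}2\ge\frac{d+2}{\sqrt8}\ge\sqrt{d+3}=|y|.
\]
For $D_6$, averaging (I) over the nodes $\pm$ gives $\ip z{u_5}\ge3s$. So
$y=u_1+u_5$ satisfies $\ip zy\ge1/(2s)+3s\ge\sqrt8=|y|$.

Finally let $\Sigma_e=B_6$. All clusters are now single vertices. Let $H$ be the
$2$-face containing $v,x_5,x_6$, and note that $|x_5-x_6|=s$.

Suppose that $H$ is not a triangle. Then the segment $x_5x_6$ contains two
vertices of $P$ at distance at most $s/2$. By \eqref{P2}, one of them,
$w=s(1,1,1,1,1,t)$ with $0\le t\le1$, has $|o-w|^2\le s/2$. For $y=u_1+w/s$, this
and \eqref{BD} give
\[
\ip zy\ge\frac1s+\frac{(5+t^2)s}2-\frac14\ge\sqrt{10+2t^2}-\frac14
>\sqrt{8+t^2}=|y|.
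\]

Suppose that $H$ is a triangle, and consider the hemispherical facet cutting out
its side $x_5x_6$. The edge $vx_6$ has diagram $B_6$ or $D_6$, and its directions
$1$ and $2$ point from $x_6$ to $x_5$ and to $x_4$. Its anchor at $x_6$ is $1$ or
$2$, so the centre of the hemisphere lies on one of these two rays. The angle
$x_4x_5x_6$ is right, so the hemisphere has diameter $x_5x_6$ or $x_4x_6$.

In the first case, (S) at $x_6$ shows that $\frac56x_6$ is a vertex of $P$. By
\eqref{ray}, $2\ip z{u_6}\ge5s+1/s$. So $y=u_1+u_6$ satisfies
$\ip zy\ge1/s+5s/2\ge\sqrt{10}>|y|$.

In the second case, (S) at $x_5$ shows that $\frac45x_5$ is a vertex of $P$. By
\eqref{ray}, $2\ip z{u_5}\ge4s+1/s$. So $y=u_1+u_5$ satisfies
$\ip zy\ge1/s+2s\ge\sqrt8=|y|$.
\end{proof}

\section{An exceptional end}\label{s:exc}

\begin{prop}\label{exc}
Neither $v$ nor $v'$ is exceptional.
\end{prop}

The proof occupies this section. Suppose that $\Sigma_v=\wt E_d$ with
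$d\in\{7,8\}$. Choose $\sigma>0$ so that the tree edges of the simplex $Q$ have
squared lengths $2\sigma^2/(\mu_i\mu_j)$, where the $\mu_i$ are the marks. The two
vertices of mark $2$ on the long chain are then at distance $\sigma$. Let $\mu$ be
the mark of the deleted node $a$. Since $e$ is not exceptional, $\mu\ge2$. The
diagrams $\Sigma_e$ with $\mu\le3$ are
\[
\begin{array}{c|cc}
&\mu=3&\mu=2\\\hline
d=7&A_5+A_2&A_7,\ \ D_6+A_1\\
d=8&E_6+A_2,\ \ A_8&D_8,\ \ E_7+A_1
\end{array}
\]
By Lemma~\ref{valid}, inequality (I) holds for all nodes of mark at least $2$.
Inequalities (II) and (II$'$) hold for all nodes, except possibly the node of
$A_1$ in Case~6. We show that $|z|\ge1$ in every case.

\subsection*{Case 1: $\mu\ge4$}

The neighbours $j$ of $a$ lie in different components of $\Sigma_e$. By (II),
$|z|^2\ge\sum_j\mu\mu_j/(8\sigma^2)=\mu^2/(4\sigma^2)$. Inequality (I) says that
$|z-x_i|\le|z|$. Applied to the two vertices of mark $2$ at distance $\sigma$, it
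gives $|z|^2\ge\sigma^2/4$. Hence $|z|^4\ge\mu^2/16\ge1$.

\subsection*{Case 2: $\Sigma_e=C+A_2$ with $C=A_5$ or $E_6$}

The anchor $m$ of $C$ has $\ell_m^2=\sigma^2/6$, and some node $i\in C$ of mark
$2$ has $\ell_i^2=2\sigma^2/3$. So $\eps(C)\ge\varphi(1/2)=2/3$ by
Lemma~\ref{est}(a).

Let $j$ and $k$ be the nodes of $A_2$, of marks $2$ and $1$ respectively. By
\eqref{two}, it suffices to show that $c_jc_k\ge1/4$, since then
$\eps(A_2)\ge1/3$. We have $c_j\ge1/2$. If (I$'$) holds for $k$, then also
$c_k\ge1/2$. Otherwise $v'$ is exceptional, and $j,k$ have marks $2,1$ there too.
Then $j$ is the anchor at both ends, so $\lambda_k=4\lambda_j>1$. Now
$c_j^2\ge\lambda_j/4$, and $c_k^2\ge1/\lambda_k$ by Lemma~\ref{valid}(d). Again
$c_jc_k\ge1/4$.

\subsection*{Case 3: $\Sigma_e=A_8$}

Number the nodes $1,\dots,8$ so that their marks are $2,4,6,5,4,3,2,1$. Then
$\alpha=A\varpi_3$ with $A>0$. By (I), $\ip z{\varpi_1}\ge2/(3A)$ and
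$\ip z{\varpi_7}\ge7/(6A)$. By (II), $\ip z{\varpi_3}\ge A$. So
$y=\varpi_1+2\varpi_3+2\varpi_7$ satisfies
$\ip zy\ge2A+3/A\ge\sqrt{24}=|y|$.

\subsection*{Case 4: $\Sigma_e=A_7$}

Here $\alpha=A\varpi_4$ and $\ell_4=\sigma/2$. As in Case~1,
$|z|\ge\sigma/2=\ell_4$. If $v'$ is exceptional, then also $|z|\ge\ell_4'$, and so
$|z|^2\ge\lambda_4\ge1$.

Otherwise $\Sigma_{v'}=\wt A_7$ and $\beta=B\theta$. For $i\le4$ we have
$\lambda_i=\lambda_{8-i}=(8-i)/(4AB)$. In particular $AB\le1$. By
Lemma~\ref{valid}(c), inequality (III) holds for all $i\ne4$, and also for $i=4$
if $AB<1$. Put $S_i=\ip z{\varpi_i}$.

If $AB=1$, then (III) gives $S_3+S_5\ge3A/2+B\ge\sqrt6=|\varpi_3+\varpi_5|$.

If $AB<1$, then (III), (III), (I) and (I$'$) give, in this order,
\[
S_1,S_7\ge\frac A4+\frac B2,\qquad S_4\ge A+\frac B2,\qquad
S_2,S_6\ge\frac3{4A},\qquad S_3,S_5\ge\frac{15}{16B}.
\]
Take
$y=2(\varpi_1+\varpi_4+\varpi_7)+\varpi_2+\varpi_3+\varpi_5+\varpi_6$, which is
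$(5,3,2,1,-1,-2,-3,-5)$ in the usual coordinates. Then
\[
\ip zy\ge3A+\frac3{2A}+3B+\frac{15}{8B}\ge\sqrt{18}+\sqrt{45/2}
>8.9>\sqrt{78}=|y|.
\]

\subsection*{Case 5: $\Sigma_e=D_8$}

We may take the anchor at $v$ to be $+$. The node $2$ has mark $2$, and
$\gamma_{+2}=1/2$. Let $m'$ be the anchor at $v'$, and put $p=\ell_+$ and
$q=\ell'_{m'}$. If $m'=\pm$, then $v'$ is exceptional and the node $2$ has mark
$2$ there too, so $c_2^2\ge\lambda_2/4=pq$. If $m'\in\{1,2\}$, then $v'$ is not
exceptional.

If $m'=+$, then $c_2^2\ge pq=\lambda_+\ge1$.

If $m'=-$, then $\gamma_{+-}=3/4$. So $\lambda_+=4pq/3$ and $g(a,b)=2pq-3/4$.
Since $\cos(\pi/4)<3/4<\cos(\pi/5)$, we have $g(a,b)\ne3/4$, and therefore
$\lambda_+>1$. By Lemma~\ref{valid}(c), $c_+^2\ge3/(4pq)$. Hence
$c_+c_2\ge\sqrt3/2$, and \eqref{two} gives $|z|^2\ge2/\sqrt3$.

If $m'=1$, then Lemma~\ref{est}(a) at $v'$ gives $|z|^2\ge\varphi(1/\sqrt8)>1$.

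If $m'=2$ and $\lambda_+>1$, then Lemma~\ref{est}(b) gives $|z|^2\ge1$.

If $m'=2$ and $\lambda_+=1$, write $\alpha=Au_+$ and $\beta=Bu_2$. Then $AB=1/2$,
$\lambda_1=2$ and $\lambda_-=4/3$. By Lemma~\ref{valid}(c), we have
$2\ip z{u_1}\ge A+B$ and $\ip z{u_-}\ge3A+B$. So $y=2u_1+u_-$ satisfies
$\ip zy\ge4A+2B\ge4=|y|$.

\subsection*{Case 6: $\Sigma_e=C+A_1$ with $C=D_6$ or $E_7$}

Call the node of $A_1$ the node $0$. It has mark $1$, so the edge $vx_0$ is
exceptional. Let $m$ be the anchor of $C$ at $v$, and let $m'\in C$ be the node of
mark $2$ on the long chain. For $D_6$ we take $m=+$, and then $m'=2$. For $E_7$,
the nodes $m$ and $m'$ are the ends of the legs of lengths $3$ and $2$. Put
$L=1/\sigma$. Then
\[
\ell_0=\ell_{m'}=\frac1L,\qquad \ell_m=\frac1{\sqrt3L},\qquad
\gamma_{mm'}=\frac1{\sqrt3},\qquad \alpha=L(\sqrt3\,\omega_m+\omega_0).
\]

Suppose that $v'$ is exceptional. The same description applies at $v'$ with the
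same node $m'$, so $\lambda_0=\lambda_{m'}$. If $F_0$ were a triangle, its two
exceptional sides would put $v$ and $v'$ in one cluster. So $\lambda_0>1$, and by
Lemma~\ref{valid}(d),
\[
|z|^2\ge c_{m'}^2+c_0^2\ge\lambda_0/4+1/\lambda_0\ge1.
\]

From now on $v'$ is not exceptional. Then (I$'$) and (II) hold for all nodes. In
particular,
\begin{equation}\label{cL}
c_0\ge L/2,\qquad c_{m'}\ge1/(2L).
\end{equation}
The anchor of $C$ at $v'$ is $m'$, or else $C=D_6$ and the anchor is $1$.

In the latter case put $s=\ell_1'$. By (II$'$) and (I$'$), we have
$\ip z{u_1}\ge1/(2s)$ and $\ip z{u_5}=\frac12\ip z{u_++u_-}\ge3s$. Take
$y=4u_1+u_2+2u_5+2\sqrt2\,\omega_0$. Using \eqref{cL}, we get
\[
\ip zy\ge\frac2s+6s+\frac1{\sqrt2L}+\sqrt2L\ge4\sqrt3+2>8.9>\sqrt{78}=|y|.
\]

So we may assume that the anchor is $m'$. Then $\Sigma_{v'}$ is $\wt D_6+\wt A_1$
or $\wt E_7+\wt A_1$, and $Q'=\Delta\times[0,\ell_0'\omega_0]$ for a simplex
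$\Delta$. Put $q=\ell'_{m'}$, so that $\ell_m'=\sqrt3q$ and $\lambda_m=q/L$. By
Lemma~\ref{valid}(c), inequality (III) holds for every $i\in C$ with
$\lambda_i>1$.

\medskip\noindent\emph{Subcase $q=L$.}
For $C=E_7$, let $j$ be the end of the leg of length $1$. By \S\ref{s:data},
$\ell_j=\sqrt7/(3L)$ and $\ell_j'=\sqrt7L/2$, so $\lambda_j=7/6$. By (III) and
\eqref{cL}, the vector $y=\sqrt7\,\omega_j+\omega_0$ satisfies
$\ip zy\ge2L+1/L\ge\sqrt8=|y|$.

For $C=D_6$, the projection of $\alpha$ to the span of $C$ is $Lu_+/\sqrt2$, and
$\beta=u_2/(\sqrt2L)$. So $\lambda_1=2$ and $\lambda_-=3/2$, and (III) gives
\[
2\ip z{u_1}\ge(L+1/L)/\sqrt2,\qquad \ip z{u_-}\ge(2L+1/L)/\sqrt2 .
\]
The vector $y=2u_1+u_-+\sqrt2\,\omega_0$ then satisfies
$\ip zy\ge(4L+2/L)/\sqrt2\ge4=|y|$.

\medskip\noindent\emph{Subcase $q>L$.}
By Lemma~\ref{est}(b), $\eps(C)\ge\sqrt3/2$. If $F_0$ is not a triangle, then
(I$'$) and (II$'$) give $c_0\ge1/2$, and so $|z|^2>1$. Hence we may assume that
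$F_0$ is a triangle, that is, $\ell_0'=L$.

Put $T=\sqrt3c_m+c_0$ and $y=2\omega_{m'}+\sqrt3\,\omega_m+\omega_0$. Then
$|y|^2=12$, and $\ip zy\ge1/L+T$ by \eqref{cL}. It remains to prove that
\begin{equation}\label{goal}
1/L+T\ge2\sqrt3 .
\end{equation}
We work in the inverted picture, where $v'=\infty$ and $v=0$. The points
$w=\sqrt3q\,\omega_m$ and $w'=w+L\omega_0$ are adjacent vertices of $Q'$, so they
are vertices of $P$.

Suppose first that $w$ and $w'$ are in one cluster. By Lemma~\ref{cluster}(a),
$v'ww'$ is a triangular face and $w$ is exceptional. A symmetry of $\Delta$
exchanges $0$ and $w$. So the edge $v'w$ again has a diagram of type $C+A_1$, in
which the direction from $w$ to $0$ plays the role of $m$. The anchor at $w$ is
this node or, for $D_6$, possibly the other one of the nodes $\pm$. In $D_6$ we
have $\gamma_{+-}=2/3$.

The distances from $w$ to its neighbours along the edges of $Q'$ are inversely
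proportional to the corresponding edge lengths in the link of $w$. In the
direction $\omega_0$ the distance is $L$, so in the direction of the anchor it is
$\sqrt3L$. By \eqref{anchor}, in the direction of $0$ it is at least
$\frac23\sqrt3L$. The neighbour of $0$ in the direction of $w$ is at distance
$1/\ell_m=\sqrt3L$. Since $F_m$ is not a triangle, these two sides of $F_m$ are
distinct, so $\sqrt3q=|w|\ge\frac53\sqrt3L$. By (I$'$) and \eqref{cL},
$T\ge3q/2+L/2\ge3L$. This proves \eqref{goal}.

Now suppose that $w$ and $w'$ are in different clusters. Since $c_0\ge L/2$, we
have $|o-w'|\le|o-w|$. So \eqref{P2} gives $|o-w'|^2\le L$, that is,
\[
2\sqrt3\,q\,c_m+2L(c_0-L/2)\ge1+3q^2-L.
\]
Since $q>L$, the left side is at most $2q(T-L/2)$. This gives the first inequality
below. The second follows from (III) for $m$ and \eqref{cL}:
\[
2T\ge L+3q+\frac{1-L}q,\qquad 2T\ge4L+\frac1q .
\]
Since $z\in Q$, we have $LT=\ip\alpha z\le1$. So the second inequality forces
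$L^2\le1/2$, and hence $L<3/4$. Averaging the two inequalities with weights $1/3$
and $2/3$ gives
\[
2T\ge3L+q+\frac{1-L/3}q\ge3L+\sqrt3 .
\]
Now $LT\le1$ forces $L\le1/\sqrt3$. On this range $1/L+3L/2$ is decreasing, so
\[
1/L+T\ge1/L+3L/2+\sqrt3/2\ge2\sqrt3.
\]
This proves \eqref{goal} and Proposition~\ref{exc}.\qed

\medskip
Propositions~\ref{generic} and~\ref{exc} together show that $d\le5$. Thus
\emph{there is no ideal Coxeter polytope in $\HH^n$ for $n\ge7$.}

\section{Simple polytopes in dimension six}\label{s:simple}

\begin{prop}\label{simple}
There is no simple ideal Coxeter polytope in $\HH^6$.
\end{prop}

\begin{proof}
Let $P$ be one, so that $d=5$. Nothing is exceptional, so
Section~\ref{s:generic} applies, and (III) holds whenever $\lambda_i>1$. Every
vertex has diagram $\wt A_5$, $\wt B_5$, $\wt C_5$ or $\wt D_5$. Hence $\Sigma_e$
is one of
\[
A_3+2A_1,\ \ B_3+2A_1,\ \ A_3+B_2,\ \ B_3+B_2,\ \ B_4+A_1,\ \ D_4+A_1,\ \
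A_5,\ \ B_5,\ \ D_5 .
\]
We contradict \eqref{budget} in each case.

\emph{There is a component $C$ of rank $3$.} At both ends, its anchor is the
middle node of $A_3$ or the node $1$ of $B_3$. Some node has
$\gamma_{mi}=1/\sqrt3$, so $\lambda_i\ge3$ and $\eps(C)\ge3/4$. Another component
contributes at least $1/4$.

\emph{Types $B_4+A_1$ and $D_4+A_1$.} We may number the component of rank $4$ so
that its anchor at $v$ is $1$. Let $0$ be the node of $A_1$. By \S\ref{s:data},
$\ell_0=\ell_1=:s$. By (II) and (I), we have $c_0,c_1\ge1/(2s)$ and
$\ip z{u_4}\ge2s$. So $y=u_1+u_4+\omega_0$ satisfies
$\ip zy\ge1/s+2s\ge\sqrt8=|y|$.

\emph{Type $A_5$.} Write $\alpha=A\theta$ and $\beta=B\theta$ with $A\le B$. By
Lemma~\ref{cycle} and (III), $\ip z{\varpi_i}\ge A$ for $i=1,5$. By (I),
$\ip z{\varpi_i}\ge2/(3A)$ for $i=2,4$. So
$y=\varpi_1+\varpi_2+\varpi_4+\varpi_5$ satisfies
\[
\ip zy\ge2A+\frac4{3A}\ge\sqrt{32/3}>\sqrt{10}=|y|.
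\]

\emph{Types $B_5$ and $D_5$.} We use the notation of \eqref{BD}, with $s\ge s'$.
If $F_2$ were a triangle, its third vertex would have the diagram
$\{a,b\}\cup(\Sigma_e\setminus\{2\})$. There the nodes $1,a,b$ are not joined to
the remaining nodes, whereas the diagram of a simple ideal vertex is connected. So
$\lambda_2=2ss'>1$, and (III) gives $\ip z{u_2}\ge(1/s+1/s')/2\ge1/s$.

If $\kappa=2$, then $\ip z{u_1}\ge s$ by (I). So $y=u_1+2u_2+u_5$ satisfies
$\ip zy\ge7s/2+2/s\ge\sqrt{28}=|y|$.

If $\kappa=\kappa'=1$, then $s^2\ge ss'=\lambda_1\ge1$, so
$\ip z{u_5}\ge5/2>|u_5|$.

If $\kappa=1$ and $\kappa'=2$, then $\lambda_1=2ss'>1$, and (III) gives
$\ip z{u_1}\ge3/(4s)$. Since $s\ge1/\sqrt2$, the vector $y=u_1+u_5$ satisfies
$\ip zy\ge3/(4s)+5s/2\ge\sqrt8=|y|$.
\end{proof}

\section{The bounds are attained}\label{s:ex}

The ideal triangle, the regular ideal tetrahedron and the regular ideal $24$-cell
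are ideal Coxeter polytopes of dimensions $2$, $3$ and $4$. In dimension $5$ there
is an ideal Coxeter simplex, as noted in \cite{FT}. Its diagram is the cycle with
labels $3,3,4,3,3,4$, and deleting any node leaves $\wt F_4$ or $\wt C_4$. A
simplex is simple, so with Propositions~\ref{generic}, \ref{exc} and~\ref{simple}
this proves Theorem~\ref{B}.

For dimension $6$, let $W$ be the Weyl group of $E_6$. Let $r$ be the simple root
at the branch node and $\varpi$ its fundamental weight. The convex hull $P$ of the
orbit $W\varpi$ is the uniform polytope known as the rectified $1_{22}$. Taking
its circumscribed ball as the Klein model, we regard $P$ as an ideal polytope in
$\HH^6$.

The stabiliser $W_0$ of $\varpi$ has type $A_2+A_2+A_1$. By Wythoff's construction
\cite[Ch.~XI]{Co}, the neighbours of $\varpi$ form the orbit $W_0(\varpi-r)$. The
projection of $-r$ to $\varpi^\perp$ is a sum of three fundamental weights, one
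from each factor of $W_0$. So the neighbours are the vertices of an orthogonal
product of two equilateral triangles and a segment, lying in a hyperplane
orthogonal to $\varpi$. Stereographic projection from $\varpi$ maps this set to a
similar one, so the link of $\varpi$ is such a product. All vertices are
equivalent under $W$, and every dihedral angle of $P$ occurs in some link. Hence
all dihedral angles of $P$ equal $\pi/2$ or $\pi/3$. This completes the proof of
Theorem~\ref{A}.

\end{document}
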